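\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gldim}{gl.dim}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\tr}{tr}
\newcommand{\op}{\mathrm{op}}
\newcommand{\lotimes}{\otimes^{\mathbf L}}

\begin{document}

\title[On the no loop conjecture over arbitrary fields]
{On the no loop conjecture for finite dimensional algebras over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the no loop conjecture is false for Artin algebras. It holds for all finite dimensional algebras over a field $K$ if and only if $K$ is separably closed, and the same is true of the strong no loop conjecture. Over every other field we construct an algebra of global dimension three with seven simple modules, one of which has a non-split self-extension. The construction is based on trivial extensions and tilting. It also determines, over any field, which algebras with radical square zero are quotients of algebras of finite global dimension.
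\end{abstract}

\maketitle

\section{Introduction}

The quiver of an Artin algebra records the extensions between its simple modules. A basic question is how much the finiteness of the global dimension restricts this quiver. Oriented cycles of any length greater than one do occur, and the \emph{no loop conjecture} predicts that loops do not: if $\Gamma$ is an Artin algebra of finite global dimension, then $\Ext^1_\Gamma(U,U)=0$ for every simple module $U$. The \emph{strong no loop conjecture} predicts the same vanishing as soon as $U$ itself has finite projective dimension. We refer to \cite{Igusa,ILP} and to the list of conjectures in \cite{ARS}. A still stronger statement is the \emph{extension conjecture}, see \cite{LM}: if $\Ext^1_\Gamma(U,U)\neq0$, then $\Ext^i_\Gamma(U,U)\neq 0$ for infinitely many $i$.

Green, Gustafson and Zacharia \cite{GGZ} proved the no loop conjecture in global dimension two. Lenzing \cite{Lenzing} showed that in a noetherian ring of finite global dimension every nilpotent element is a sum of commutators. This implies the conjecture for algebras over an algebraically closed field, see Igusa \cite{Igusa}. By localising Lenzing's trace at an idempotent, Igusa, Liu and Paquette \cite{ILP} proved the strong no loop conjecture over algebraically closed fields. Their proof applies whenever the local algebra attached to $U$ is commutative modulo the square of its radical.

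Over other fields a loop $x$ may be twisted, in the sense that $x\lambda=\sigma(\lambda)x$ for a non-trivial automorphism $\sigma$ of the endomorphism field of $U$. Such a loop is itself a commutator, so traces do not detect it. Extending scalars does not help either, because the loop becomes an arrow between two different conjugate vertices. To our knowledge the conjectures have remained open in this situation. In this paper we show that they fail, and we find exactly the fields over which the first two hold.

\medskip
\noindent\textbf{Theorem.} (see Thm.~\ref{thm:fields}) {\it Let $K$ be a field.
\begin{enumerate}
\item If $K$ is not separably closed, then there is a finite dimensional $K$-algebra $\Gamma$ of global dimension $3$, with seven simple modules, such that $\Ext^1_\Gamma(U,U)\neq0$ for a simple module $U$.
\item If $K$ is separably closed, then the strong no loop conjecture holds for all finite dimensional $K$-algebras.
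\end{enumerate}}
\medskip

Thus there are counterexamples over $\mathbb Q$, over $\mathbb R$ and over every finite field. By \cite{GGZ} their global dimension is as small as possible. Part (2) goes beyond \cite{ILP} only for imperfect fields, where the local algebra of $U$ need not be commutative. Part (1) is a special case of the following result, which shows that commutators are the only obstruction to the existence of a loop.

\medskip
\noindent\textbf{Theorem.} (see Thm.~\ref{thm:main}) {\it Let $D$ be a finite dimensional algebra over any field, whose radical $J$ satisfies $J^2=0$. Then $D$ is a quotient of a finite dimensional algebra of finite global dimension if and only if $J=[D,J]$. In this case $D\cong\Gamma/\Gamma f\Gamma$ for an algebra $\Gamma$ of global dimension at most $3$ and an idempotent $f\in\Gamma$.}
\medskip

Our construction bears some resemblance to the approach of Chaparro, Schroll and Solotar \cite{CSS} to the first Hochschild cohomology of the trivial extension of a gentle algebra. They split this space along the two summands of the extension, and they describe its homological part by cyclic pairs, that is, by pairs of paths running in opposite directions. Similar pairs, for which we borrow their term, appear here one degree lower, and we use them to construct algebras.

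Under the hypothesis $J=[D,J]$, we realise $D$ as a corner of a larger trivial extension $A=B\ltimes X$. In $A$, each loop of $D$ is traded for cycles at a second vertex, and these are sums of cyclic pairs whose composition in the opposite order is zero. The pairs are given by square zero $2\times2$ matrices. For an untwisted loop such matrices span only $\mathfrak{sl}_2$. For a twisted loop, four families of them span all $2\times 2$ matrices, provided that the twist moves the cross-ratio of their kernels. This makes $A$ a quotient of an algebra of global dimension two. After adjoining one more vertex, a single tilting step turns the corner $D$ into a quotient.

The extension conjecture over algebraically closed fields is not decided by our examples. We also leave open the following.

\medskip
\noindent\textbf{Question:} Does the second theorem characterise the quotients of algebras of finite global dimension without the hypothesis $J^2=0$?
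\medskip

Throughout, $K$ is a field. Algebras are finite dimensional and unital over $K$. Modules are finite dimensional left modules unless otherwise stated, and $K$ acts centrally on bimodules.

\section{Background}

For an algebra $A$ we write $J_A$ for its radical and $n(A)$ for the number of isomorphism classes of simple $A$-modules. For an $A$-bimodule $X$, we denote by $[A,X]$ the span of the elements $[a,x]=ax-xa$. If $e\in A$ is an idempotent, then
\begin{equation}\label{eq:count}
n(A)=n(eAe)+n(A/AeA).
\end{equation}
The $A$-modules annihilated by $e$ are closed under extensions. Hence
\begin{equation}\label{eq:ext}
\Ext^1_A(U,U')=\Ext^1_{A/AeA}(U,U')
\end{equation}
for all $A/AeA$-modules $U$ and $U'$.

\begin{definition}
The \emph{trivial extension} $B\ltimes X$ of an algebra $B$ by a bimodule $X$ is the space $B\oplus X$ with product $(b,x)(b',x')=(bb',bx'+xb')$. Given orthogonal idempotents $e,e'$ of an algebra $A$, a \emph{cyclic pair} is a pair $(u,v)$ with $u\in eAe'$ and $v\in e'Ae$.
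\end{definition}

We will use two known results. Recall that an $A$-module $T$ is \emph{tilting} if it has projective dimension at most one, $\Ext^1_A(T,T)=0$, and there is an exact sequence $0\to A\to T^0\to T^1\to0$ with $T^0,T^1\in\add T$.

\begin{proposition}[\cite{HR,Miyashita}]\label{prop:tilting}
Let $T$ be a tilting $A$-module and let $\Gamma=\End_A(T)^{\op}$. Then $\gldim\Gamma\leq\gldim A+1$ and $n(\Gamma)=n(A)$.
\end{proposition}

The second result is the functoriality of Hochschild homology with respect to bimodules.

\begin{proposition}[{\cite[Section 2.4]{Keller}}]\label{prop:keller}
Let $R$ and $R'$ be algebras. An object $Y$ of the derived category of $R$-$R'$-bimodules which is perfect over $R'$ induces a map $Y_*\colon HH_*(R)\to HH_*(R')$. The assignment $Y\mapsto Y_*$ is additive on distinguished triangles, and $(Y\lotimes_{R'}Y')_*=Y'_*\circ Y_*$. If $Y=R'$, with left action given by a homomorphism $R\to R'$, then $Y_*$ is the map induced by this homomorphism.
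\end{proposition}

\section{Commutators in quotients of algebras of finite global dimension}

In this section we establish the necessary condition. For a quotient $D$ as below, the results of \cite{Lenzing,ILP} give the inclusion $J_D\subseteq[D,D]$. If $D/J_D$ is not separable, this can be weaker than what we need. We therefore carry out the same filtration argument in Hochschild homology of degrees zero and one, as Keller does for algebras of finite global dimension in \cite[Section 2.5]{Keller}.

\begin{proposition}\label{prop:necessary}
Let $q\colon\Gamma\to D$ be a surjective homomorphism of algebras. Suppose that every simple $D$-module has finite projective dimension over $\Gamma$. Then $J_D=[D,J_D]$.
\end{proposition}

\begin{proof}
Put $\overline\Gamma=\Gamma/J_\Gamma$ and $\overline D=D/J_D$. Let $p\colon\Gamma\to\overline\Gamma$, $p'\colon D\to\overline D$ and $\overline q\colon\overline\Gamma\to\overline D$ be the projections.

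For every right $\Gamma$-module $M$, the hypothesis gives $\Tor_i^\Gamma(M,\overline D)=0$ for $i\gg0$. So the minimal complex of projective right $D$-modules representing $M\lotimes_\Gamma D$ is bounded, that is, $M\lotimes_\Gamma D$ is perfect over $D$. Consider the $\overline\Gamma$-$\Gamma$-bimodule $G=\bigoplus_{i\geq0}J_\Gamma^i/J_\Gamma^{i+1}$. By Proposition~\ref{prop:keller}, the complex $G\lotimes_\Gamma D$ induces a map $g\colon HH_*(\overline\Gamma)\to HH_*(D)$. We claim that
\begin{equation}\label{eq:factor}
g\circ p_*=q_*\qquad\text{and}\qquad p'_*\circ g=\overline q_*.
\end{equation}

The map $g\circ p_*$ is induced by $G\lotimes_\Gamma D$, viewed as a complex of $\Gamma$-$D$-bimodules. The radical filtration of $\Gamma$ and additivity show that it equals the map induced by $\Gamma\lotimes_\Gamma D=D$. This is the first equality.

The map $p'_*\circ g$ is induced by $G\lotimes_\Gamma\overline D$, which has finite dimensional total homology. Since $\overline D$ is semisimple, every $\overline\Gamma$-$\overline D$-bimodule is perfect over $\overline D$. Hence $p'_*\circ g$ depends only on the class of $G\lotimes_\Gamma\overline D$ in the Grothendieck group of $\overline\Gamma$-$\overline D$-bimodules. As $J_\Gamma$ is nilpotent, restriction identifies this group with the Grothendieck group of $\Gamma$-$\overline D$-bimodules. There the radical filtration shows that the class is that of $\Gamma\lotimes_\Gamma\overline D=\overline D$. This proves the claim.

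Now let $x\in J_D$ and lift it to $\widetilde x\in J_\Gamma$. Since $p(\widetilde x)=0$, the first equality in \eqref{eq:factor} shows that the class of $x$ in $HH_0(D)$ is zero. Thus $x=b(\xi)$ for some $\xi\in D\otimes D$, where $b$ is the Hochschild differential, $b(u\otimes v)=uv-vu$. The image of $\xi$ in $\overline D\otimes\overline D$ is a cycle.

The map $\overline q$ is the projection onto a direct factor, so $\overline q_*$ is surjective. By \eqref{eq:factor}, so is $p'_*$. Therefore there are a cycle $\zeta\in D\otimes D$ and an element $\eta\in D^{\otimes3}$ such that
\[
\xi-\zeta-b(\eta)\in J_D\otimes D+D\otimes J_D.
\]
Applying $b$ gives $x\in[D,J_D]$.
\end{proof}

The next lemma explains why trivial extensions appear.

\begin{lemma}\label{lem:split}
Let $D$ be an algebra whose radical $J$ satisfies $J^2=0$ and $J=[D,J]$. Put $S=D/J$. Then $J=[S,J]$ and $D\cong S\ltimes J$.
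\end{lemma}

\begin{proof}
Since $J^2=0$, the radical is an $S$-bimodule and $J=[S,J]$. Let $Z$ be the centre of $S$. The quotient $J'=J/[Z,J]$ is a module over $S\otimes_ZS^{\op}\cong\End_Z(S)$, so it is a direct sum of copies of simple factors $S_i$ of $S$. The reduced trace shows that $S_i\neq[S_i,S_i]$. As $J'=[S,J']$, we obtain $J'=0$.

In other words $\mathfrak mJ=J$, where $\mathfrak m$ is the kernel of the multiplication $Z\otimes Z\to Z$. By Nakayama's lemma, some $u\in1+\mathfrak m$ annihilates $J$. The element $u$ is central in $S\otimes S^{\op}$, and it acts as the identity on $S$ and as zero on $J$. Hence $HH^2(S,J)=\Ext^2_{S\otimes S^{\op}}(S,J)=0$, and the extension $D\to S$ splits.
\end{proof}

\section{Trivial extensions as quotients of algebras of global dimension three}

We can now state the classification.

\begin{theorem}\label{thm:main}
Let $D$ be an algebra whose radical $J$ satisfies $J^2=0$. The following are equivalent.
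\begin{enumerate}
\item $D\cong\Gamma/\Gamma f\Gamma$ for an algebra $\Gamma$ with $\gldim\Gamma\leq3$ and an idempotent $f\in\Gamma$.
\item $D$ is a quotient of an algebra of finite global dimension.
\item $J=[D,J]$.
\end{enumerate}
If these conditions hold and $D/J$ is generated by $r$ elements as a $K$-algebra, then $\Gamma$ can be chosen with $n(\Gamma)=n(D)+r+5$.
\end{theorem}

The proof uses three constructions, which we give in \ref{sub:pairs}, \ref{sub:two} and \ref{sub:tilt}.

\subsection{Cyclic pairs}\label{sub:pairs}

Let $S$ be a semisimple algebra generated by $\theta_1,\dots,\theta_r$. Let $J$ be an $S$-bimodule and put $D=S\ltimes J$. Set $m=r+3$ and $(t_2,\dots,t_m)=(0,1,\theta_1,\dots,\theta_r)$. We define columns $a_i$ and rows $b_i$ with entries in $S$ by
\[
a_1=\begin{pmatrix}1\\0\end{pmatrix},\quad b_1=\begin{pmatrix}0&1\end{pmatrix},\qquad
a_i=\begin{pmatrix}t_i\\1\end{pmatrix},\quad b_i=\begin{pmatrix}1&-t_i\end{pmatrix}\quad(2\leq i\leq m).
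\]
Note that $b_ia_i=0$ for all $i$. For $\xi\in M_2(J)$ we write $\tr\xi=\xi_{11}+\xi_{22}$.

\begin{lemma}\label{lem:span}
We have
\[
\sum_{i=1}^m a_iJb_i=\{\xi\in M_2(J)\mid\tr\xi\in[S,J]\}.
\]
In particular, this sum equals $M_2(J)$ if and only if $J=[S,J]$.
\end{lemma}

\begin{proof}
For $y\in J$ and $i\geq2$ we have
\[
a_1yb_1=\begin{pmatrix}0&y\\0&0\end{pmatrix},\qquad
a_iyb_i=\begin{pmatrix}t_iy&-t_iyt_i\\y&-yt_i\end{pmatrix}.
\]
As $t_2=0$ and $t_3=1$, the matrices with $i\leq3$ span the matrices of trace zero. The traces of the remaining ones span $J_0=\sum_j[\theta_j,J]$.

The identity $[st,y]=[s,ty]+[t,ys]$ shows that the elements $s\in S$ with $[s,J]\subseteq J_0$ form a subalgebra. This subalgebra contains the generators $\theta_j$, so $J_0=[S,J]$.
\end{proof}

We view $M_{m+3}(D)$ as an algebra of block matrices, with blocks labelled $0,c,1,\dots,m$. The block $c$ has size two and all the others have size one. Let $e_0,e_c,e_1,\dots,e_m$ be the corresponding idempotents. Table~\ref{table} defines subspaces $B\subseteq M_{m+3}(S)$ and $X\subseteq M_{m+3}(J)$ block by block. We put $A=B\oplus X$.

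\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c||c|c|c|}
\hline
$B$ & $0$ & $c$ & $j$\\ \hline\hline
$0$ & $S$ & $0$ & $0$\\ \hline
$c$ & $S^{2\times1}$ & $Ke_c$ & $0$\\ \hline
$i=j$ & $S$ & $Kb_i$ & $K$\\ \hline
$i\neq j$ & $S$ & $Kb_i$ & $0$\\ \hline
\end{tabular}
\qquad
\begin{tabular}{|c||c|c|c|}
\hline
$X$ & $0$ & $c$ & $j$\\ \hline\hline
$0$ & $J$ & $J^{1\times2}$ & $0$\\ \hline
$c$ & $J^{2\times1}$ & $M_2(J)$ & $a_jJ$\\ \hline
$i=j$ & $J$ & $J^{1\times2}$ & $0$\\ \hline
$i\neq j$ & $J$ & $J^{1\times2}$ & $J$\\ \hline
\end{tabular}
\medskip
\caption{The blocks of $B$ and $X$, for $1\leq i,j\leq m$.}
\label{table}
\end{table}

\begin{proposition}\label{prop:A}
The space $A$ is a subalgebra of $M_{m+3}(D)$, isomorphic to $B\ltimes X$. It has the following properties.
\begin{enumerate}
\item $e_0Ae_0=D$, and $(1-e_0)Ae_0$ is a free right $D$-module.
\item $e_iAe_i=Ke_i$ for $1\leq i\leq m$.
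\item If $J=[S,J]$, then $e_cAe_c=Ke_c+\sum_{i=1}^me_cAe_iAe_c$.
\item $e_0Ae_0=S+e_0Ae_cAe_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $B$ is a subalgebra containing all the block idempotents, and $X^2=0$. The definition of $X$ imposes conditions only on the columns $j=1,\dots,m$. Since $Be_j=Ke_j$, we have $XB\subseteq X$. The blocks of $BX$ that have to be checked are
\[
(BX)_{0j}=S\cdot0=0,\qquad (BX)_{cj}=a_jJ,\qquad (BX)_{jj}=b_ja_jJ=0.
\]
Hence $BX\subseteq X$, and $A=B\ltimes X$.

Statements (1) and (2) can be read off from Table~\ref{table}, since $Ae_0$ is a full column of $M_{m+3}(D)$. For $y\in J$, the elements $a_iy\in e_cAe_i$ and $b_i\in e_iAe_c$ form a cyclic pair. By Lemma~\ref{lem:span} the products $a_iyb_i$ span $M_2(J)$ when $J=[S,J]$, which gives (3). Finally, (4) holds because $J^{1\times2}\cdot S^{2\times1}=J$.
\end{proof}

\subsection{Algebras of global dimension two}\label{sub:two}

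We use a form of the inductive construction of quasi-hereditary algebras, see \cite{DR}. Let $\Lambda$ be an algebra and let $R$ be a semisimple algebra. Let $M$ be a $\Lambda$-$R$-bimodule, let $N$ be an $R$-$\Lambda$-bimodule, and let $\mu\colon M\otimes_RN\to\Lambda$ be a map of $\Lambda$-bimodules. Then
\begin{equation}\label{eq:adjoin}
\Lambda'=\begin{pmatrix}\Lambda&M\\N&R\oplus(N\otimes_\Lambda M)\end{pmatrix}
\end{equation}
is an associative algebra. For $u,u'\in M$ and $v,v'\in N$, its products are given by the module structures and by
\begin{gather*}
u\cdot v=\mu(u\otimes v),\qquad v\cdot u=v\otimes u,\qquad u\cdot(v\otimes u')=\mu(u\otimes v)u',\\
(v\otimes u)\cdot v'=v\,\mu(u\otimes v'),\qquad (v\otimes u)\cdot(v'\otimes u')=v\,\mu(u\otimes v')\otimes u'.
\end{gather*}

\begin{lemma}\label{lem:adjoin}
Suppose that $\gldim\Lambda\leq2$ and that $M$ and $N$ are projective over $\Lambda$. Then $\gldim\Lambda'\leq2$ and $n(\Lambda')=n(\Lambda)+n(R)$.
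\end{lemma}

\begin{proof}
Let $e\in\Lambda'$ be the identity of $\Lambda$. Then $e\Lambda'e=\Lambda$ and $\Lambda'/\Lambda'e\Lambda'=R$, so the formula for $n(\Lambda')$ follows from \eqref{eq:count}.

By construction $\Lambda'e\Lambda'\cong\Lambda'e\otimes_\Lambda e\Lambda'$. This is a projective left $\Lambda'$-module, because $e\Lambda'=\Lambda\oplus M$ is projective over $\Lambda$. As $R$ is semisimple, every $\Lambda'$-module annihilated by $e$ has projective dimension at most one.

For any $\Lambda'$-module $Y$ there is an exact sequence
\[
0\longrightarrow Y_1\longrightarrow\Lambda'e\otimes_\Lambda eY\longrightarrow Y\longrightarrow Y_2\longrightarrow0
\]
with $eY_1=eY_2=0$. The functor $\Lambda'e\otimes_\Lambda-$ preserves projectives, and it is exact because $\Lambda'e=\Lambda\oplus N$ is projective over $\Lambda$. So $\Lambda'e\otimes_\Lambda eY$ has projective dimension at most two. The same then holds for its image in $Y$, and hence for $Y$.
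\end{proof}

\begin{proposition}\label{prop:cover}
Let $A$ be an algebra with orthogonal idempotents $\varepsilon_1,\dots,\varepsilon_s$ whose sum is $1$. Suppose that for each $l$ there is a semisimple subalgebra $R_l\subseteq\varepsilon_lA\varepsilon_l$, with identity $\varepsilon_l$, such that
\[
\varepsilon_lA\varepsilon_l=R_l+\sum_{h<l}\varepsilon_lA\varepsilon_hA\varepsilon_l.
\]
Then $A$ is a quotient of an algebra $\Lambda$ with $\gldim\Lambda\leq2$ and $n(\Lambda)=\sum_ln(R_l)$.
\end{proposition}

\begin{proof}
We argue by induction on $s$. If $s=1$, then $A=R_1$. Suppose that $s>1$, and put $\varepsilon=\varepsilon_s$, $e=1-\varepsilon$ and $R=R_s$. By induction there is a surjection $\pi\colon\Lambda\to eAe$ with $\gldim\Lambda\leq2$ and $n(\Lambda)=\sum_{l<s}n(R_l)$. Choose a $K$-linear section $\iota$ of $\pi$, and define
\[
M=\Lambda\otimes_KeA\varepsilon,\qquad N=\varepsilon Ae\otimes_K\Lambda,\qquad
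\mu\big((\lambda\otimes u)\otimes(v\otimes\lambda')\big)=\lambda\,\iota(uv)\,\lambda'.
\]
The map $\mu$ is well defined on $M\otimes_RN$. Both $M$ and $N$ are free over $\Lambda$, so Lemma~\ref{lem:adjoin} applies to the algebra $\Lambda'$ in \eqref{eq:adjoin}.

Define $\pi_M(\lambda\otimes u)=\pi(\lambda)u$ and $\pi_N(v\otimes\lambda)=v\pi(\lambda)$. Then
\[
\pi\mu(\alpha\otimes\beta)=\pi_M(\alpha)\pi_N(\beta)\qquad(\alpha\in M,\ \beta\in N).
\]
Consequently $\pi$, $\pi_M$, $\pi_N$, the inclusion of $R$ and the map $\beta\otimes\alpha\mapsto\pi_N(\beta)\pi_M(\alpha)$ define a homomorphism $\Lambda'\to A$. Its image contains $eAe$, $eA\varepsilon$, $\varepsilon Ae$ and $R+\varepsilon AeA\varepsilon=\varepsilon A\varepsilon$, so it is surjective.
\end{proof}

At the cost of one more simple module, an arbitrary quotient can be turned into a quotient by an idempotent ideal.

\begin{lemma}\label{lem:z}
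Let $A=\Lambda/I$ with $\gldim\Lambda\leq2$. There are an algebra $\Delta$ and an idempotent $z\in\Delta$ such that
\begin{enumerate}
\item $\gldim\Delta\leq2$ and $n(\Delta)=n(\Lambda)+1$,
\item $\Delta/\Delta z\Delta\cong A$,
\item the module $\Delta(1-z)$ embeds into $\Delta z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose generators $\rho_1,\dots,\rho_d$ of the ideal $I$, with $d\geq1$. Let $M$ be the free left $\Lambda$-module with basis $u_1,\dots,u_d$, and let $N$ be the free right $\Lambda$-module with basis $v_1,\dots,v_d$. Take $R=K$ and $\mu(\lambda u_i\otimes v_j\lambda')=\delta_{ij}\lambda\rho_i\lambda'$. Let $\Delta$ be the algebra \eqref{eq:adjoin}, and let $z$ be the identity of $R$.

Then (1) is Lemma~\ref{lem:adjoin}, and (2) holds because the image of $\mu$ is $I$. Right multiplication by $u_1$ maps $\Delta(1-z)=\Lambda\oplus N$ to $\Delta z$ by $(\lambda,v)\mapsto(\lambda u_1,v\otimes u_1)$. This map is injective, since $u_1$ belongs to a basis of $M$.
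\end{proof}

\subsection{From corners to quotients}\label{sub:tilt}

The last step is the usual construction of a tilting module from a left approximation. The quotient that it produces is of the kind occurring in $\tau$-tilting reduction \cite{Jasso}. We give a direct proof of what we need.

\begin{proposition}\label{prop:corner}
Let $A$ be a quotient of an algebra $\Lambda$ with $\gldim\Lambda\leq2$. Let $e_0\in A$ be an idempotent and put $D=e_0Ae_0$. Suppose that $(1-e_0)Ae_0$ is a free right $D$-module. Then $D\cong\Gamma/\Gamma f\Gamma$ for an idempotent $f$ of an algebra $\Gamma$ with $\gldim\Gamma\leq3$ and $n(\Gamma)=n(\Lambda)+1$.
\end{proposition}

\begin{proof}
Let $\Delta$ and $z$ be as in Lemma~\ref{lem:z}. The algebra $(1-z)\Delta(1-z)$ maps onto $A$, so $e_0$ lifts to an idempotent $\varepsilon\in\Delta$ orthogonal to $z$. Put $g=1-\varepsilon-z$. We identify homomorphisms between the projective modules $\Delta\varepsilon$, $\Delta z$ and $\Delta g$ with right multiplications.

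Choose $w_1,\dots,w_p\in g\Delta\varepsilon$ lifting a basis of the right $D$-module $(1-e_0)Ae_0$. Choose also a $K$-basis $y_1,\dots,y_q$ of $g\Delta z$, and consider the map
\[
\varphi\colon\Delta g\longrightarrow P=(\Delta\varepsilon)^p\oplus(\Delta z)^q,\qquad
x\longmapsto(xw_1,\dots,xw_p,xy_1,\dots,xy_q).
\]
Every homomorphism $\Delta g\to\Delta z$ factors through $\varphi$. In particular $\varphi$ is injective, by Lemma~\ref{lem:z}(3). The kernel of $g\Delta\varepsilon\to(1-e_0)Ae_0$ is $g\Delta z\Delta\varepsilon$, so
\[
g\Delta\varepsilon=\sum_iw_i\,\varepsilon\Delta\varepsilon+\sum_jy_j\,z\Delta\varepsilon.
\]
Hence every homomorphism $\Delta g\to\Delta\varepsilon$ also factors through $\varphi$.

Let $C$ be the cokernel of $\varphi$ and put $T=\Delta\varepsilon\oplus\Delta z\oplus C$. The module $C$ has projective dimension at most one, and the factorisation properties above give $\Ext^1_\Delta(C,\Delta\varepsilon\oplus\Delta z)=0$. As $\Ext^1_\Delta(C,-)$ is right exact and $C$ is a quotient of $P$, we also have $\Ext^1_\Delta(C,C)=0$. Together with the exact sequence
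\[
0\longrightarrow\Delta\longrightarrow\Delta\varepsilon\oplus\Delta z\oplus P\longrightarrow C\longrightarrow0,
\]
this shows that $T$ is a tilting module. By Proposition~\ref{prop:tilting}, the algebra $\Gamma=\End_\Delta(T)^{\op}$ satisfies $\gldim\Gamma\leq3$ and $n(\Gamma)=n(\Lambda)+1$.

Let $f\in\Gamma$ be the projection onto $\Delta z\oplus C$. Then $\Gamma/\Gamma f\Gamma=\varepsilon\Delta\varepsilon/\mathfrak a$, where $\mathfrak a$ is spanned by the endomorphisms of $\Delta\varepsilon$ which factor through $\Delta z$ or through $C$. Those which factor through $\Delta z$ span $\varepsilon\Delta z\Delta\varepsilon$, and $\varepsilon\Delta\varepsilon/\varepsilon\Delta z\Delta\varepsilon=D$. It remains to show that every composite $\Delta\varepsilon\to C\to\Delta\varepsilon$ lies in $\varepsilon\Delta z\Delta\varepsilon$.

A map $C\to\Delta\varepsilon$ is given by elements $h_i\in\varepsilon\Delta\varepsilon$ and $h'_j\in z\Delta\varepsilon$ such that
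\[
\sum_iw_ih_i+\sum_jy_jh'_j=0.
\]
The images of the $w_i$ in $A$ are linearly independent over $D$. Reducing this equation modulo $\Delta z\Delta$, we find that every $h_i$ lies in $\varepsilon\Delta z\Delta\varepsilon$. A map $\Delta\varepsilon\to C$ lifts to $P$, so it is given by elements $x_i\in\varepsilon\Delta\varepsilon$ and $x'_j\in\varepsilon\Delta z$. The composite is $\sum_ix_ih_i+\sum_jx'_jh'_j$, and this belongs to $\varepsilon\Delta z\Delta\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (1) implies (2), and (2) implies (3) by Proposition~\ref{prop:necessary}.

Assume (3). By Lemma~\ref{lem:split} we may write $D=S\ltimes J$, with $S$ semisimple and $J=[S,J]$. Let $A$ be the trivial extension constructed in \ref{sub:pairs}. By Proposition~\ref{prop:A}(2)--(4), the idempotents
\[
e_1,\ \dots,\ e_m,\ e_c,\ e_0,
\]
taken in this order, satisfy the hypothesis of Proposition~\ref{prop:cover}. The semisimple subalgebras are $Ke_1,\dots,Ke_m,Ke_c$ and $S$. Therefore $A$ is a quotient of an algebra $\Lambda$ with $\gldim\Lambda\leq2$ and $n(\Lambda)=m+1+n(S)=n(D)+r+4$. By Proposition~\ref{prop:A}(1) we can apply Proposition~\ref{prop:corner}, which gives (1) with $n(\Gamma)=n(D)+r+5$.
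\end{proof}

\section{Loops and separably closed fields}

We now return to the no loop conjecture. Let $\Gamma$ be a basic algebra and let $U$ be the simple module of a primitive idempotent $e$. The algebra
\[
D_U=\Gamma\big/\big(J_\Gamma^2+\Gamma(1-e)\Gamma\big)
\]
is local with radical square zero, and its simple module is $U$. Its radical $eJ_\Gamma e/eJ_\Gamma^2e$ is non-zero if and only if $\Ext^1_\Gamma(U,U)\neq0$.

\begin{theorem}\label{thm:fields}
Let $K$ be a field.
\begin{enumerate}
\item If $K$ is not separably closed, then there is a finite dimensional $K$-algebra $\Gamma$ with $\gldim\Gamma=3$ and $n(\Gamma)=7$ which has a simple module $U$ with $\Ext^1_\Gamma(U,U)\neq0$.
\item If $K$ is separably closed, and $U$ is a simple module of finite projective dimension over a finite dimensional $K$-algebra $\Gamma$, then $\Ext^1_\Gamma(U,U)=0$.
\end{enumerate}
In particular, each of the no loop conjecture and the strong no loop conjecture holds over $K$ if and only if $K$ is separably closed.
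\end{theorem}

\begin{proof}
(1) Choose a finite Galois extension $L=K(\theta)$ with $L\neq K$, and a non-trivial $K$-automorphism $\sigma$ of $L$. Let
\[
D=L\oplus Lx,\qquad x^2=0,\qquad x\lambda=\sigma(\lambda)x\quad(\lambda\in L).
\]
The radical of $D$ is $J=Lx$. We have $[\theta,\lambda x]=(\theta-\sigma(\theta))\lambda x$ and $\theta\neq\sigma(\theta)$, so $J=[D,J]$. Theorem~\ref{thm:main}, with $r=1$, gives an algebra $\Gamma$ with $\gldim\Gamma\leq3$ and $n(\Gamma)=7$ such that $\Gamma/\Gamma f\Gamma\cong D$.

The $D$-module $D$ is a non-split extension of the simple module $U=D/J$ by $J\cong U$. Hence $\Ext^1_\Gamma(U,U)\neq0$ by \eqref{eq:ext}. The global dimension of $\Gamma$ is exactly three, since algebras of global dimension at most two have no loops \cite{GGZ}.

(2) We may assume that $\Gamma$ is basic. Put $D=D_U$ and $J=J_D$. Since $K$ is separably closed, the division algebra $L=D/J$ is a purely inseparable field extension of $K$. The kernel $\mathfrak m$ of the multiplication $L\otimes_KL\to L$ is therefore nilpotent. By Proposition~\ref{prop:necessary} we have $J=[D,J]=\mathfrak mJ$, and so $J=0$.
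\end{proof}

\begin{example}
Let $K=\mathbb R$, $L=\mathbb C$ and $\theta=\mathrm i$, and let $\sigma$ be complex conjugation. The columns $a_1,\dots,a_4$ define the points $\infty,0,1,\mathrm i$ of the projective line. Since $x\mathrm i=-\mathrm ix$, the fourth cyclic pair gives
\[
a_4\,x\,b_4=\begin{pmatrix}\mathrm ix&-x\\x&\mathrm ix\end{pmatrix}.
\]
This matrix has trace $2\mathrm ix\neq0$, although $b_4a_4=0$. If $x$ commuted with $\mathbb C$ the trace would be zero, and Proposition~\ref{prop:A}(3) would have no analogue.

The algebra $\Gamma\otimes_{\mathbb R}\mathbb C$ has global dimension three and no loops, in agreement with \cite{Lenzing,Igusa}. The loop of $\Gamma$ becomes an oriented cycle of length two, whose vertices are exchanged by complex conjugation. Taking $K=\mathbb F_2$ and $L=\mathbb F_4$ instead, we obtain a finite ring of global dimension three with a loop.
\end{example}

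In Theorem~\ref{thm:fields}(1) we have $\Ext^i_\Gamma(U,U)=0$ for all $i>3$. This gives the following.

\begin{corollary}
The extension conjecture fails over every field which is not separably closed.
\end{corollary}

Finally, we determine which loops can occur.

\begin{corollary}
Let $F$ be a finite dimensional division algebra over $K$ and let $E$ be an $F$-bimodule. The following are equivalent.
\begin{enumerate}
\item There are a basic algebra $\Gamma$ of finite global dimension and a primitive idempotent $e\in\Gamma$ such that $e\Gamma e/eJ_\Gamma e\cong F$ and, under this isomorphism, $eJ_\Gamma e/eJ_\Gamma^2e\cong E$ as bimodules.
\item $E=[F,E]$.
\end{enumerate}
In this case $\Gamma$ can be chosen of global dimension at most three.
\end{corollary}

\begin{proof}
If (1) holds, apply Proposition~\ref{prop:necessary} to the quotient $D_U$, where $U$ is the simple module of $e$. If (2) holds, apply Theorem~\ref{thm:main} to $D=F\ltimes E$ and pass to a basic algebra of the resulting $\Gamma$. For the simple $D$-module $U$ we then have $D_U\cong D$.
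\end{proof}

\end{document}
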